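\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}[1]{\mathbb F_{#1}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbf H}
\newcommand{\II}{\mathbf I}
\newcommand{\mt}{\mathcal T}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title[Diameter of Cayley graphs of classical groups]{Diameter of Cayley
graphs of classical groups with generating sets containing an element of
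small support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Babai's conjecture predicts that every connected Cayley graph of a
non-Abelian finite simple group $G$ has diameter $(\log|G|)^{O(1)}$. For
linear, symplectic and unitary groups this is known when one of the
generators is a transvection. We show that, over fields which are not too
large, the rank one condition can be relaxed to a power of the dimension.
If $G$ is $SL(n,q)$, $Sp(n,q)$, $SU(n,q)$ or $\Omega^{\epsilon}(n,q)$, and
a generating set $X$ contains an element $g\neq1$ with
$\rk(g-1)\log q\leq n^{1/50}$, then $\Cay(G,X)$ has diameter at most $n^C$
for an absolute constant $C$.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a generating set of a finite group $G$. The \emph{length} of
$h\in G$ is the least number of factors needed to express $h$ as a product
of elements of $X\cup X^{-1}$. The largest length that occurs is the
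diameter of the Cayley graph $\Cay(G,X)$. The central problem about this
quantity is due to Babai \cite[Conjecture 1.7]{BS}.
\begin{conj}\label{conj:Babai}
There is an absolute constant $c$ such that
$\diam(\Cay(G,X))\leq(\log|G|)^c$ for all non-Abelian finite simple groups
$G$ and all generating sets $X$ of $G$.
\end{conj}
For groups of Lie type of bounded rank the conjecture is a theorem of
Pyber and Szab\'o \cite{PS} and of Breuillard, Green and Tao \cite{BGT},
who built on the work of Helfgott \cite{Helfgott}. For alternating groups,
Helfgott and Seress \cite{HS} obtained a quasipolynomial bound. Much less
is known for classical groups of large dimension $n$ over a small field
$\FF q$. Here the conjecture asks for $(n\log q)^{O(1)}$, whereas the
bound of Halasi, Mar\'oti, Pyber and Qiao \cite{HMPQ}, which improves on
\cite{BY}, is $q^{O(n(\log n)^2)}$. See \cite{EMST} for a recent account.

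In this paper a \emph{classical group} is a quasisimple group $SL(n,q)$,
$Sp(n,q)$, $SU(n,q)$ or $\Omega^\epsilon(n,q)$, where in the last case $q$
is odd if $n$ is odd. Its natural module is $V=K^n$, with $K=\FF{q^2}$ in
the unitary case and $K=\FF q$ otherwise. The \emph{support} of $g\in G$
is the number $\supp(g)=\dim (g-1)V$. Logarithms are to base $2$.

Babai, Beals and Seress \cite{BBS} proved a polynomial diameter bound for
$A_n$ when some non-identity generator moves at most $0.33n$ points.
Guided by this, Pyber divided the classical case of Conjecture
\ref{conj:Babai} into three tasks (see \cite{Halasi}), each to be carried
out with words of length $(n\log q)^{O(1)}$:
\begin{itemize}
\item reach a non-identity element of support at most $cn$, for some
$c<1$;
\item pass from such an element to one of minimal support;
\item pass from an element of minimal support to the whole group.
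\end{itemize}
Halasi \cite{Halasi} settled the third task for $SL(n,p)$, where the
elements of minimal support are the transvections. Garonzi, Halasi and
Somlai \cite{GHS} and then Eberhard \cite{Eberhard} extended his theorem
to all the classical groups generated by transvections; the groups
$\Omega^\epsilon(n,q)$ were left open. Eberhard and Jezernik \cite{EJ}
carried out the first two tasks for random generators and bounded $q$.

For arbitrary generating sets, the arguments of \cite{Halasi,GHS,Eberhard}
are tied to support $1$. Our main result carries out the second and the
third task, in all four families, from any element whose support is at
most a small power of $n$.
\begin{thm}\label{thm:main}
Let $G$ be a classical group of dimension $n$ over $\FF q$, and let $X$ be
a generating set of $G$ containing an element $g\neq 1$ with
\[
\supp(g)\log q\leq n^{1/50}.
\]
Then $\diam(\Cay(G,X))\leq n^C$, where $C$ is an absolute constant.
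\end{thm}
Nothing is assumed about the order of $g$ or about the other generators.
\begin{cor}
The bound of Conjecture \ref{conj:Babai} holds for every generating set of
$G/Z(G)$ which contains the image of a non-scalar element $g$ having an
eigenspace of codimension at most $n^{1/50}/(2\log q)$.
\end{cor}
Indeed, a lift $X$ of such a set generates the perfect group $G$, so some
$x\in X$ does not commute with $g$. Theorem \ref{thm:main} applies once
the commutator of $g$ and $x$ is added to $X$.
\begin{rem}
We have not optimised the exponent $1/50$, but our method does not reach
support $cn$, so the second task remains open in its full range. Theorem
\ref{thm:main} also says nothing when $\log q>n^{1/50}$, while the
theorems on transvections hold for every $q$.
\end{rem}

In $A_n$, commutators of random conjugates shrink a small support. In a
classical group they typically double it. Two conjugates of an element of
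support $k$ have a commutator of bounded support only in special position,
and the positions we use are cut out by about $k^2$ equations. We show
that such equations can be solved by short words.

To state this uniformly, put $E=V\oplus V^*$ and
$R=\End(V)\times\End(V^*)$ if $G=SL(V)$. Put $E=V$ and $R=\End(V)$ in the
other cases. Thus $G\subset R\subseteq\End(E)$, and the rank of an element
of $R$ means its rank on $E$.
\begin{thm}\label{thm:corner}
Let $G$, $X$ and $g$ be as in Theorem \ref{thm:main}. Let $e,f\in R$ have
rank at most $20\supp(g)$, and let $\rho\in R$. Then $ehf=e\rho f$ for
some $h\in G$ of length at most $n^C$, where $C$ is an absolute constant.
\end{thm}
In other words, a small block of the matrix of a short word can be
prescribed at will, in any pair of bases. In Section \ref{sec:reduction}
we deduce Theorem \ref{thm:main} from this. The proof of Theorem
\ref{thm:corner} has three steps. In Section \ref{sec:orbits} we show that
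short words move a vector to exponentially many places. In Section
\ref{sec:test} we use this to build a random short element of small
support which detects every additive character of $R$. In Section
\ref{sec:corner} an entropy argument shows that half of the values of a
block are attained, and a character sum then gives all of them.

\section{Notation and basic tools}\label{sec:basic}
We fix $G$, $X$ and $g$ as in Theorem \ref{thm:main}, with
$1\in X=X^{-1}$. We write $p$ for the characteristic, $k=\supp(g)$ and
$s=n^{1/50}$. If $n$ is bounded then so is $|G|$, so we assume that $n$ is
sufficiently large. The constants implied by $O(\cdot)$ and $\gg$ are
absolute.

We write $Y^L$ for the set of products of $L$ elements of $Y$, and
$[x,y]=xyx^{-1}y^{-1}$. An element is \emph{short} if its length is at
most $n^C$. Here $C$ is an absolute constant, which is increased a bounded
number of times during the proof. In this sense a product of $n^{O(1)}$
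short elements is short.

The space $E$ carries a non-degenerate $G$-invariant form $(\cdot,\cdot)$.
It is linear in the first variable and satisfies
$(y,x)=\varepsilon\overline{(x,y)}$, where $\varepsilon=\pm1$ and the bar
is trivial outside the unitary case. In the linear case the form is
$(v+\phi,w+\psi)=\psi(v)+\phi(w)$. In the orthogonal case it is the polar
form of the invariant quadratic form $Q$.

The \emph{components} of $E$ are $V$ and $V^*$ in the linear case, and $V$
alone otherwise. A subspace is \emph{split} if it is a sum of subspaces of
the components, or equivalently, the image of an idempotent of $R$. A
vector $x$ is \emph{singular} if it lies in a component, $(x,x)=0$, and,
in the orthogonal case, $Q(x)=0$.

For $h\in G$ let $U_h=(h-1)E$. This is a split subspace of dimension at
most $2\supp(h)$, and the fixed space of $h$ is $U_h^\perp$. We put
$U=U_g$.

The algebra $R$ is closed under taking adjoints $\rho\mapsto\rho^*$, and
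$h^*=h^{-1}$ for $h\in G$. If $A=e^*E$ and $B=fE$, then the equation
$ehf=e\rho f$ says that
\begin{equation}\label{eq:pairing}
(a,hb)=(a,\rho b)\qquad\text{for all }a\in A,\ b\in B.
\end{equation}
Outside the linear case, the right side can be any sesquilinear function
on $A\times B$.

Let $\Tr:R\to\FF p$ be the trace on $E$ regarded as an $\FF p$-space. The
bilinear form $\Tr(\rho\rho')$ on $R$ is non-degenerate. For $c\in\FF p$
let $\chi(c)=\exp(2\pi ic/p)$, and let $\|c\|$ be the distance from $c/p$
to $\ZZ$, so that $|\chi(c)-1|\geq\|c\|$. If $e,f$ are idempotents, the
characters of the additive group $eRf$ are the functions
$y\mapsto\chi(\Tr(\zeta y))$ with $\zeta\in fRe$. For any $e,f\in R$,
\begin{equation}\label{eq:size}
\log|eRf|\leq 2\rk(e)\rk(f)\log q .
\end{equation}

Our first lemma makes no claim about lengths.
\begin{lem}\label{lem:witt}\leavevmode
\begin{enumerate}
\item[(a)] Let $e,f\in R$ have rank at most $r$, where
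$1\leq r\leq\sqrt n$, and let $\rho\in R$. Then $ehf=e\rho f$ for some
$h\in G$ of support $O(r)$.
\item[(b)] Let $\Pi,W_1,W_2$ be split subspaces such that, in each
component, $\Pi$ has dimension at most $2$ and $W_1,W_2$ have codimension
at least $2$. Then $h\Pi\cap W_1=h\Pi\cap W_2=0$ for some $h\in G$ of
support $O(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) All maps in this proof respect components, and in the orthogonal case
``form'' means quadratic form. Let $A,B$ be as in \eqref{eq:pairing}.
Choose a split subspace $N$ which is orthogonal to $A+\rho B$ and is an
orthogonal sum of $r$ hyperbolic planes. Every form on $B$ of the relevant
type, degenerate or not, is induced by an injective linear map $B\to N$.
Choose such a map $\iota$ for the difference between the given form on $B$
and its pull-back under $\rho$. Then $\rho+\iota:B\to E$ is an injective
isometry, and it satisfies \eqref{eq:pairing}.

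Both $B$ and its image lie in a non-degenerate split subspace $N'$ of
dimension $O(r)$. By Witt's theorem, or its analogue for a pair of dual
spaces, $\rho+\iota$ extends to an isometry of $N'$. Extend it by the
identity on $N'^\perp$. Multiplying by an isometry of a hyperbolic plane
in $N'^\perp$ corrects the determinant, spinor norm or Dickson invariant,
and gives an element of $G$.

(b) A vector space is not the union of two proper subspaces, so each
component contains a plane meeting both $W_i$ trivially. Hence there is
$\rho\in R$, injective on $\Pi$, with $\rho\Pi\cap W_i=0$ for $i=1,2$.
Choose split subspaces $A_i\leq W_i^\perp$ of dimension at most $4$ with
$\rho\Pi\cap A_i^\perp=0$. Now apply (a) with $A=A_1+A_2$ and $B=\Pi$.
\end{proof}

The next lemma is a form of escape from subvarieties \cite{EMO}. It is
proved by a chain of subspaces, as is \cite[Theorem 3.1]{Halasi}. Here $R$
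is regarded as a vector space over $\FF p$.
\begin{lem}\label{lem:escape}
Let $j$ and $d$ be bounded by absolute constants, and let
$F(h_1,\ldots,h_j)$ be a vector-valued polynomial of degree at most $d$ in
$h_1,\ldots,h_j\in R$. If $F$ is non-zero at some tuple of elements of
$G$, then it is non-zero at a tuple of short elements.
\end{lem}
\begin{proof}
Passing to a coordinate, we may assume that $F$ takes values in $\FF p$.
The restrictions of such polynomials to $G\times\cdots\times G$ form a
translation invariant space of dimension $n^{O(1)}$. Let $I_L$ be the
subspace of those vanishing on $X^L\times\cdots\times X^L$. A function
lies in $I_{L+1}$ exactly when all its left translates by
$X\times\cdots\times X$ lie in $I_L$. So the descending chain $(I_L)$ is
constant from its first repetition on. It ends in $0$, and therefore
$I_L=0$ for some $L=n^{O(1)}$.
\end{proof}
Since $h^{-1}=h^*$ is linear in $h$, inverses may appear in $F$.

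Suppose that $k\leq2$. By Lemma \ref{lem:witt}(b) some $h\in G$ satisfies
$hU\cap U=0$. This is the non-vanishing of an exterior product of bounded
degree, so $h$ can be taken short. The element $ghgh^{-1}$ has fixed space
$U^\perp\cap(hU)^\perp$, hence support $2k$. After adding at most two such
elements to $X$ and changing $g$, we may and do assume that
\[
k\geq3,\qquad k\log q\leq 4s.
\]

Let $z,y$ be orthogonal singular vectors, lying in different components in
the linear case. Define $T(z,y)\in G$ by
\[
T(z,y)x=x+(x,z)y-\varepsilon(x,y)z .
\]
Then $hT(z,y)h^{-1}=T(hz,hy)$ for $h\in G$. The map $T$ turns sums in
either variable into products, as long as the vectors involved are
singular and pairwise orthogonal. We use these two facts without comment.
If $z,y$ are linearly independent, we call $T(z,y)$ a \emph{root element}.
By Witt's theorem the root elements form one conjugacy class of $G$. In
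the linear case they are the transvections.

The following is a linear version of the fact that two permutations with
exactly one moved point in common have a $3$-cycle as their commutator.
\begin{lem}\label{lem:root}
There are $e,f\in R$ of rank at most $2k+2$, and $\rho\in R$, such that
$[hgh^{-1},g]$ is a root element for every $h\in G$ with $ehf=e\rho f$.
\end{lem}
\begin{proof}
We first find singular vectors $a,b$ such that $z=(g-1)a$ and $(g-1)b$ are
non-zero, singular, and orthogonal to $a$ and $b$ respectively. In the
linear case take any $a\in V^*$ and $b\in V$ moved by $g$.

In the other cases we take $b=a$. The value $((g-1)x,x)$ depends only on
the class of $x$ in $V/U^\perp$, a space of dimension $k\geq3$. By the
Chevalley--Warning theorem it vanishes at some $a\notin U^\perp$. (In the
unitary case we have two quadratic equations in $2k$ variables over
$\FF q$.) Adding a vector from a hyperbolic plane orthogonal to $U+Ka$, we
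make $a$ singular. Then $a$ and $ga$ are singular and orthogonal, so $z$
is singular.

We impose on $h$ the conditions
\begin{equation}\label{eq:rankone}
(u,hu')=(u,a)(b,u')\qquad(u\in U+Ka,\ u'\in U).
\end{equation}
Outside the linear case we also fix $y\in z^\perp\setminus(U+Ka)$ and
require $(y,hz)=1$. All this follows from one condition of the form
\eqref{eq:pairing} with $\dim A,\dim B\leq2k+2$.

Let $z'=h(g-1)b$ and $g'=hgh^{-1}$. The vector $z'$ is singular, and by
\eqref{eq:rankone} it is orthogonal to $U+Ka$. It is independent of $z$:
either the two lie in different components, or they are separated by $y$.
For $u\in U$, \eqref{eq:rankone} shows that $h^{-1}u-(u,a)b$ lies in
$U^\perp$, and so is fixed by $g$. Therefore
\[
g'u=u+(u,a)z'=T(a,z')u .
\]
An isometry $c$ fixing $U$ pointwise commutes with $g$, because
$(c-1)(g-1)=0=(g-1)(c-1)$. Applying this to $c=T(a,z')^{-1}g'$ and using
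$gz'=z'$, we get
\[
[g',g]=[T(a,z'),g]=T(a,z')T(ga,z')^{-1}=T(-z,z').\qedhere
\]
\end{proof}

\begin{lem}\label{lem:width}
In a classical group $H$ of dimension $m\geq10$, every element is a
product of $O(m^3)$ root elements.
\end{lem}
\begin{proof}
By \cite[Theorem 1.1]{LS}, if $\mathcal C$ is a non-trivial conjugacy
class of a non-Abelian finite simple group $S$, then $\mathcal C^j=S$ for
some $j=O(\log|S|/\log|\mathcal C|)$. So the symmetric set $Y$ of products
of at most $O(m^2)$ root elements maps onto $H/Z(H)$. Thus $Y$ generates
$H$ and $|Y|\geq|H|/m$. Along a geodesic in $\Cay(H,Y)$, the closed
neighbourhoods of every third vertex are disjoint. Hence $Y^{3m}=H$.
\end{proof}

\begin{lem}\label{lem:T}
There is a set $\mt$ of short elements of support $O(k)$ with the
following properties.
\begin{enumerate}
\item[(a)] $\mt$ spans $R$ over $\FF p$.
\item[(b)] Let $\Pi\leq E$ be a two-dimensional subspace, and let $W$ be a
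split subspace of codimension at least $2$ in each component. Then
$t\Pi\cap U^\perp=t\Pi\cap W=0$ for some $t\in\mt$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), given $0\neq D\in R$ we need $t\in\mt$ with $\Tr(tD)\neq0$. For
(b), given a basis $d_1,d_2$ of $\Pi$ we need $t\in\mt$ such that
\begin{equation}\label{eq:wedge}
(td_1\wedge td_2)\otimes(td_1\wedge td_2)\neq0\quad\text{in }
\textstyle\bigwedge^2(E/U^\perp)\otimes\bigwedge^2(E/W).
\end{equation}
Each condition is the non-vanishing of a polynomial of degree at most $4$
in $t$.

Each condition is satisfied by an element of $G$ of bounded support. For
(b) this follows from Lemma \ref{lem:witt}(b). For (a), note that the
spaces $U_x$ span $E$ as $x$ runs over the root elements. So there are
root elements $x,y$ with $(y-1)D(x-1)\neq0$, and then
$\Tr((x-1)\rho(y-1)D)\neq0$ for some $\rho\in R$. By Lemma
\ref{lem:witt}(a) we can replace $\rho$ by an element $h\in G$ of bounded
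support. Now one of $xhy$, $xh$, $hy$, $h$ will do.

An element of bounded support lies in a naturally embedded classical
subgroup of bounded dimension at least $10$. By Lemma \ref{lem:width} it
is a product of boundedly many root elements. By Lemmas \ref{lem:witt}(a)
and \ref{lem:root} it is then of the form
$\prod_{i=1}^jh_ig^{\pm1}h_i^{-1}$ with $j$ bounded. Lemma
\ref{lem:escape} allows us to replace the $h_i$ by short elements while
keeping the required condition. Let $\mt$ consist of the products so
obtained.
\end{proof}

\section{The reduction of Theorem \ref{thm:main} to Theorem
\ref{thm:corner}}\label{sec:reduction}
In this section we assume Theorem \ref{thm:corner}. We also use
\cite[Theorem 1.2]{Eberhard}: the groups $SL(n,q)$, $SU(n,q)$ and
$Sp(n,q)$ have diameter $(n\log q)^{O(1)}$ with respect to any generating
set containing a transvection. For these groups it is therefore enough to
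find one short transvection.

By Theorem \ref{thm:corner} and Lemma \ref{lem:root} there is a short root
element. This settles the linear case, so for the rest of the section
$E=V$.
\begin{lem}\label{lem:rootgroup}
There is a root element $T(z,y)$ such that $T(z,\lambda y)$ is short for
every $\lambda\in K$.
\end{lem}
\begin{proof}
Let $T(z,b)$ be a short root element. Theorem \ref{thm:corner} gives a
short conjugate $T(b',y)$ with $b',y\in\langle z,b\rangle^\perp$. We can
also make $z,b,b',y$ linearly independent: take two vectors of
$\langle z,b\rangle^\perp$ which are independent modulo
$\langle z,b\rangle$, and prescribe an invertible matrix of pairings
between them and $b',y$.

Given $\lambda$, Theorem \ref{thm:corner} now gives a short conjugate
$T(c,d)$ such that $(b,c)=\lambda$, $(d,b')=1$, and the other six pairings
of $c,d$ with $z,b,b',y$ vanish. Both $T(c,d)$ and $T(b',y)$ fix $z$. The
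first maps $b$ to $b+\lambda d$, and the second maps $d$ to $d+y$. Hence
\[
[T(c,d),T(z,b)]=T(z,\lambda d),\qquad
[T(b',y),T(z,\lambda d)]=T(z,\lambda y).\qedhere
\]
\end{proof}

We recall the standard properties of the unipotent radical
\[
H_z=\{h\in G\mid hz=z,\ (h-1)z^\perp\subseteq Kz\}
\]
of the stabiliser of a singular point $\langle z\rangle$. Each $h\in H_z$
acts on $z^\perp$ as $x\mapsto x-\varepsilon(x,w)z$ for a unique
$w\in z^\perp/Kz$, which we call its \emph{parameter}. For example,
$T(z,y)$ has parameter $y$. Taking parameters is a surjective homomorphism
$H_z\to z^\perp/Kz$, equivariant under the stabiliser of $z$. Its kernel
$Z_z$ is central in $H_z$ and consists of $1$ and the transvections of $G$
with centre $\langle z\rangle$. In the orthogonal case $Z_z=1$. Finally,
$H_z$ is transitive on the singular points not orthogonal to $z$.

\begin{lem}\label{lem:radical}
With $z$ as in Lemma \ref{lem:rootgroup}, every element of $z^\perp/Kz$ is
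the parameter of a short element of $H_z$.
\end{lem}
\begin{proof}
Let $u\in H_z$ be short, with parameter $y_0\notin Kz$. Consider the short
elements $h$ satisfying
\[
(z,hz)=(z,hy)=(y_0,hy)=0,\qquad(y_0,hz)=1.
\]
The short element $T(hz,\lambda hy)$ fixes $z$ and maps $y_0$ to
$y_0+\lambda hy$. So its commutator with $u$ has parameter $\lambda hy$.
For any $w\notin\langle z,y_0\rangle$, Theorem \ref{thm:corner} provides
such an $h$ with $(w,hy)=1$. Hence the vectors $hy$ span
$\langle z,y_0\rangle^\perp$. Multiplying at most $n$ of our commutators,
we obtain every parameter in $\langle z,y_0\rangle^\perp/Kz$.

Apply this first with $y_0=y$, and then with some
$y_0\in\langle z,y\rangle^\perp\setminus\langle z,y\rangle$. The two
resulting hyperplanes of $z^\perp/Kz$ are distinct, so their sum is the
whole space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $G$ is unitary, or symplectic with $q$ odd. Then $H_z$ is
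non-Abelian, so two of the elements given by Lemma \ref{lem:radical} do
not commute. Their commutator is a short transvection.

In the remaining cases $Z_z$ has a complement $P$ in $H_z$ consisting of
short elements. In the orthogonal case $P=H_z$. In the symplectic case
with $q$ even, $H_z$ is an elementary Abelian $2$-group, and we generate
$P$ by short lifts of an $\FF2$-basis of $z^\perp/Kz$.

By Theorem \ref{thm:corner} there is $L=n^{O(1)}$ such that no non-zero
vector is orthogonal to all of $X^Lz$. Choose $z'\in X^Lz$ with
$(z,z')\neq0$, and let
\[
\mathcal O=\{hu\langle z'\rangle\mid h\in X^L,\ u\in P\}.
\]
For every singular point $\langle w\rangle$ there is $h\in X^L$ with
$(h^{-1}w,z)\neq0$. Therefore
\begin{equation}\label{eq:points}
\langle w\rangle=huc\langle z'\rangle\qquad
\text{for some }h\in X^L,\ u\in P,\ c\in Z_z .
\end{equation}
In the orthogonal case $c=1$, so every singular point is the image of
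$\langle z\rangle$ under a short element. Then every $H_w$ consists of
short elements. In particular all root elements are short, and Lemma
\ref{lem:width} finishes the proof.

Finally let $G$ be symplectic with $q$ even. We claim that the line
$\langle z,z'\rangle$ contains a third point which is the image of
$\langle z\rangle$ under a short element. This is clear if $\mathcal O$
contains all points. Otherwise $\mathcal O$ is not $X$-invariant, because
$G$ is transitive on points. Apply \eqref{eq:points} to some
$\langle w\rangle\in X\mathcal O\setminus\mathcal O$. Then $c\neq1$, and
$c\langle z'\rangle=u^{-1}h^{-1}\langle w\rangle$ is the required point.

Write the three points as $\langle z_1\rangle$, $\langle z_2\rangle$,
$\langle z_3\rangle$ with $z_3=z_1+z_2$. Each $H_{z_i}$ contains a
conjugate $P_i$ of $P$, of index $q$, which consists of short elements.
Let $S\leq\langle z,z'\rangle^\perp$ be totally isotropic of dimension
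$4$. The three homomorphisms $S\to H_{z_i}/P_i$ given by
$v\mapsto T(z_i,v)P_i$ have a non-zero vector $v$ in their common kernel.
So the elements $T(z_i,v)$ are short. Direct calculation shows that
$T(z_3,v)^{-1}T(z_1,v)T(z_2,v)$ is the transvection
$x\mapsto x+(z_1,z_2)(x,v)v$.
\end{proof}

\section{Orbits of exponential size}\label{sec:orbits}
We now begin the proof of Theorem \ref{thm:corner}. We shall use the
following \emph{selection principle}. Suppose that a family of
vector-valued functions has no common zero on some set, and that all their
coordinate functions lie in a space of dimension $N$. Then some subfamily
of at most $N$ members has no common zero on that set. To see this, choose
members whose coordinates span the same space as those of the whole
family.

Put $\Lambda_0=\lfloor c_0n/k^6\rfloor$, where $c_0>0$ is a sufficiently
small absolute constant. Thus $\Lambda_0\gg s^{44}$.
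\begin{lem}\label{lem:branching}
For every integer $1\leq\Lambda\leq\Lambda_0$ there is a set $Y$ with
$1\in Y\subseteq\mt\cup\{1,g\}$ and $|Y|=O(\Lambda k^5)$, such that
$|Y^{3\Lambda}v|\geq2^\Lambda$ for every $v\in E$ moved by $g$.
\end{lem}
\begin{proof}
We construct sets $Y_0\subseteq\cdots\subseteq Y_\Lambda=Y$ with
$|Y_i|=O((i+1)k^5)$. Write $W_i=\sum_{t\in Y_i}U_t$. By the choice of
$c_0$ we shall have $\dim W_i\leq n-2$.

By Lemma \ref{lem:T}(b), for every $0\neq u\in U$ there is $t\in\mt$ with
$tu\notin U$. By the selection principle, $2k$ elements of $\mt$ suffice
for all $u$. Let $Y_0$ consist of these together with $1$ and $g$.

Given $Y_{i-1}$, we add elements of $\mt$ to obtain a set $Y_i$ with the
following property. For every $t_0\in Y_0$ and every two-dimensional
$\Pi\leq U+U_{t_0}$, some $t\in Y_i$ satisfies
\begin{equation}\label{eq:plane}
t\Pi\cap U^\perp=t\Pi\cap W_{i-1}=0 .
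\end{equation}
This is possible by Lemma \ref{lem:T}(b). The coordinates of the tensor in
\eqref{eq:wedge} are polynomials of degree $4$ over $K$ in the pair
$(d_1,d_2)$, which ranges over a space of dimension $O(k)$. So $O(k^4)$
new elements suffice for each $t_0$, and $O(k^5)$ suffice in total.

We show by induction that $|Y_i^{3i}v|\geq2^i$ whenever $gv\neq v$. Let
$i\geq1$, and choose $t_0\in Y_0$ with $t_0(gv-v)\notin U$. One of $t_0v$
and $t_0gv$, say $v'$, lies outside $v+U$. Thus
$\Pi=\langle gv-v,v'-v\rangle$ is a two-dimensional subspace of
$U+U_{t_0}$. Take $t\in Y_i$ as in \eqref{eq:plane}. The three vectors
$tv,tgv,tv'\in Y_i^3v$ are distinct modulo $U^\perp$, so at least two of
them are moved by $g$. These two lie in different cosets of $W_{i-1}$, and
every element of $Y_{i-1}$ preserves each coset of $W_{i-1}$. The
induction hypothesis now gives two disjoint subsets of $Y_i^{3i}v$, each
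of size at least $2^{i-1}$.
\end{proof}

The words in this proof depend on $v$. A slowly varying measure removes
that dependence.
\begin{lem}\label{lem:measure}
Let $1\leq\Lambda\leq\Lambda_0$ be an integer, and let $W\leq E$ have
dimension $r$. There are a set $Y$ of $O(r+\Lambda k^5)$ elements of
support $O(k)$, and a probability measure $\mu$ on short elements of
$\langle Y\rangle$, such that
\begin{equation}\label{eq:spread}
\mu\{h\mid hw=w'\}\leq2^{2-\Lambda}\qquad(0\neq w\in W,\ w'\in E).
\end{equation}
If $W=E$ and $\Lambda=\Lambda_0$, then in addition
\begin{equation}\label{eq:moved}
\mu\{h\mid h^{-1}gh\,w\neq w\}\gg s^{-7}\qquad(0\neq w\in E).
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lem:T}(b) and the selection principle, there are
$t_1,\ldots,t_r\in\mt$ such that the map
\begin{equation}\label{eq:code}
w\mapsto((g-1)t_1w,\ldots,(g-1)t_rw)
\end{equation}
is injective on $W$. Add them to the set of Lemma \ref{lem:branching}, and
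let $Y$ be the result of closing under inverses. Let $\ell$ be the length
function of $\Gamma=\langle Y\rangle$ with respect to $Y$. Let $\mu_0$ be
the probability measure on $\Gamma$ proportional to $2^{-\ell(h)/(5n)}$.
Then
\begin{equation}\label{eq:slow}
\tfrac12\mu_0(h)\leq\mu_0(\gamma h)\leq2\mu_0(h)
\qquad(h\in\Gamma,\ \gamma\in Y^{5n}).
\end{equation}

Let $0\neq w\in W$ and $w'\in\Gamma w$. Since $\dim E\leq2n$, the set
$Y^{2n}w'$ has the same span as $\Gamma w$. This span contains every
$t_iw$, so some vector of $Y^{2n}w'$ is moved by $g$. Lemma
\ref{lem:branching} gives $|Y^{5n}w'|\geq2^\Lambda$. By \eqref{eq:slow},
each vector of $Y^{5n}w'$ is at least half as likely a value of $hw$ as
$w'$ is. Therefore
\begin{equation}\label{eq:spread0}
\mu_0\{h\mid hw=w'\}\leq2^{1-\Lambda}.
\end{equation}

Now let $W=E$ and $\Lambda=\Lambda_0$, and put
$\theta_0=\mu_0\{h\mid(g-1)hw\neq0\}$. By \eqref{eq:slow}, each of the
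$r\leq2n$ vectors $(g-1)t_ihw$ is non-zero with probability at most
$2\theta_0$. So with probability at least $1/2$, at most $8n\theta_0$ of
them are non-zero. Since \eqref{eq:code} is injective, this leaves at most
$(2n|U|)^{8n\theta_0}$ possibilities for $hw$. Comparing with
\eqref{eq:spread0}, we get
\[
8n\theta_0\log(2n|U|)\geq\Lambda_0-2 .
\]
As $\log(2n|U|)=O(s)$ and $\Lambda_0/n\gg s^{-6}$, it follows that
$\theta_0\gg s^{-7}$.

Finally, the elements with $\ell(h)>10n\log|G|$ have total measure at most
$1/|G|$. All other elements of $\Gamma$ are short. Let $\mu$ be $\mu_0$
conditioned on these.
\end{proof}

\section{Detecting characters with elements of small support}\label{sec:test}
The aim of this section is the following statement.
\begin{thm}\label{thm:test}
There are a number $\theta\gg s^{-26}$ and a probability measure $\nu$ on
short elements of support $O(k)$ such that
\[
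\EE_{t\sim\nu}\,\|\Tr((t-1)D)\|^2\geq\theta\qquad\text{for all }0\neq D\in R.
\]
\end{thm}
For small $p$ it is enough to make the trace non-zero. For large $p$ we
must also keep it away from the small residues, and the next two lemmas
serve this purpose.

Let $k_1=2k+\max_{t\in\mt}\supp(t)$. An element $u\in G$ of support at
most $k_1$ has minimal polynomial of degree $O(k)$ over $K$. So we can fix
an integer $d$, with $s\leq d=O(s)$, such that the subring $\FF p[u]$ of
$R$ has at most $2^d$ elements for every such $u$. Let
$\Xi\subset\overline{\FF p}$ be the set of roots of the cyclotomic
polynomials of degree at most $d$. It contains $1$ and is closed under
inversion. Since $\varphi(m)\geq\sqrt{m/2}$, we have $|\Xi|\leq2d^3$. Put
$p_0=8k^2d^3=O(s^5)$.

The first half of the next proof is a rank argument in the style of Frankl
and Wilson \cite{FW}.
\begin{lem}\label{lem:eigenvalue}
If $p>p_0$, then some short element of support at most $k_1$ has an
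eigenvalue on $V$ outside $\Xi$.
\end{lem}
\begin{proof}
In this proof eigenvalues, determinants and traces $\tr$ refer to $V$.
Take $\mu$ from Lemma \ref{lem:measure} with $W=E$ and
$\Lambda=\Lambda_0$, and let $\mathcal C=\{hgh^{-1}\mid\mu(h)>0\}$. For a
fixed $0\neq w\in U$, the vector $hw\in U_{hgh^{-1}}$ takes at least
$2^{\Lambda_0-2}$ values. Hence $|\mathcal C|\geq2^{\Lambda_0-2}/|U|$, and
$\log|\mathcal C|\gg s^{44}$.

We may assume that for all $x,y\in\mathcal C$ the eigenvalues of $xy^{-1}$
lie in $\Xi$. Let $P$ be a polynomial of degree less than $|\Xi|$ with
$P(1)=1$ which vanishes on $\Xi\setminus\{1\}$. Then $\tr P(xy^{-1})$ is
the algebraic multiplicity of the eigenvalue $1$, read modulo $p$. This
multiplicity lies between $n-2k$ and $n$, and $p>2k$. So
\[
F(x,y)=\prod_{i=1}^{2k}\big(\tr P(xy^{-1})-n+i\big)
\]
is non-zero exactly when $xy^{-1}$ is unipotent. As $F$ is a polynomial of
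degree at most $2k|\Xi|=O(s^4)$ in the entries of $x$, the matrix
$(F(x,y))_{x,y\in\mathcal C}$ has rank at most
$(n^2+1)^{2k|\Xi|}<|\mathcal C|$. Its diagonal entries are non-zero, so it
is not a diagonal matrix. We obtain a short unipotent element $u_0\neq1$
of support at most $2k$.

By Lemma \ref{lem:T}(a) there is $t\in\mt$ with $\tr(u_0t)\neq\tr(t)$. The
matrix $u_0^j=\sum_{i=0}^{2k}\binom ji(u_0-1)^i$ is a polynomial in $j$,
and we consider the polynomial in two variables
\[
\Delta(j,\tau)=\det(\tau-u_0^jt).
\]
It depends on $j$, by the choice of $t$. In a basis extending a basis of
$(u_0-1)V$, at most $2k$ rows of $u_0^jt$ involve $j$. So the degree of
$\Delta$ in $j$ is at most $4k^2$.

Divide $\Delta$ by all its factors of the form $\tau-\xi$ with
$\xi\in\overline{\FF p}$. The quotient $\Delta_1$ is monic of positive
degree in $\tau$, and for each $\xi\in\Xi$ the polynomial
$\Delta_1(j,\xi)$ is non-zero. As $4k^2|\Xi|\leq p_0<p$, some integer
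$0\leq j\leq p_0$ is a root of none of these polynomials. For this $j$ the
element $u_0^jt$ is as required.
\end{proof}

The next proof adapts an argument of Konyagin \cite{Konyagin}. It uses the
theorem of Blanksby and Montgomery \cite{BM}: a non-zero algebraic integer
of degree $m$, all of whose conjugates have modulus at most
$1+(30m^2\ln 6m)^{-1}$, is a root of unity.
\begin{lem}\label{lem:konyagin}
There are a short element $u$ of support $O(k)$, an integer $L=O(s^4)$,
and an element $\omega\in R$ which is non-zero on each component of $E$,
such that
\[
\frac1{L+1}\sum_{j=0}^L\|\Tr(u^jD)\|^2\gg s^{-10}
\]
for every $D\in R$ with $\Tr(\omega D)\neq0$.
\end{lem}
\begin{proof}
If $p\leq p_0$, take $u=\omega=1$ and $L=0$. Otherwise take $u$ from Lemma
\ref{lem:eigenvalue}, and let $L=d^4+d$.

Two of the $2^{d+1}$ subset sums of $1,u,\ldots,u^d$ coincide, and the
same holds with $u^{d^3}$ in place of $u$. So there are monic polynomials
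$P_1,P_2\in\ZZ[\tau]$ of degree at most $d$, with coefficients in
$\{0,\pm1\}$ and non-zero constant terms, such that
$P_1(u)=P_2(u^{d^3})=0$. Put $P_3(\tau)=P_2(\tau^{d^3})$. Let
$F\in\ZZ[\tau]$ be the monic greatest common divisor of $P_1$ and $P_3$
over $\QQ$, and let $\omega=F(u)$.

The complex roots of $P_2$ have modulus less than $2$. Hence those of $F$
are non-zero and have modulus less than $2^{1/d^3}\leq1+d^{-3}$. Since $d$
is large, $F$ is a product of cyclotomic polynomials of degree at most
$d$. On each component $u$ has an eigenvalue outside $\Xi$, so $\omega$ is
non-zero there.

Suppose that $\|\Tr(u^jD)\|<1/(d+1)$ for all $0\leq j\leq L$. Let $c_j$ be
the integer of least modulus representing $\Tr(u^jD)$. Define a
$\QQ$-linear functional $c$ on polynomials of degree at most $L$ by
$c(\tau^j)=c_j$. If $P$ is one of the polynomials $\tau^iP_1$ or
$\tau^iP_3$ and has degree at most $L$, then $c(P)$ is divisible by $p$
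and has modulus less than $p$. So $c(P)=0$. By B\'ezout's identity $F$ is
a rational linear combination of these polynomials. Thus $c(F)=0$, which
gives $\Tr(\omega D)=0$.

Consequently, if $\Tr(\omega D)\neq0$ then the average in the statement is
at least $(L+1)^{-1}(d+1)^{-2}\gg s^{-6}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:test}]
Let $g_1,g_2$ be independent copies of the random conjugate $h^{-1}gh$ in
\eqref{eq:moved}. By \eqref{eq:size}, the space
$\mathcal D=(g_2-1)R(g_1-1)$ has dimension $O(s^2)$ over $\FF p$. The
element $\omega$ generates $R$ as a two-sided ideal, and $\mt$ spans $R$.
So the functionals $D'\mapsto\Tr(t_1\omega t_2D')$, where
$t_1,t_2\in\mt$, have no common zero on $\mathcal D\setminus\{0\}$. Select
a list of $O(s^2)$ pairs $(t_1,t_2)$ with the same property, depending
only on $g_1$ and $g_2$.

Choose a pair from this list, an integer $0\leq j\leq L$, and
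$\alpha,\beta\in\{0,1\}$, uniformly and independently. Let $\nu$ be the
distribution of
\[
t=g_1^{\alpha}\,t_1u^jt_2\,g_2^{\beta}.
\]
This element is short and has support $O(k)$.

Fix $D\neq0$. By \eqref{eq:moved}, $(g_2-1)D\neq0$ with probability
$\gg s^{-7}$. For $\rho\in R$, we have $\rho(g_1-1)\neq0$ exactly when
$g_1$ moves some vector of $\rho^*E$. A second use of \eqref{eq:moved}
therefore shows that $D'=(g_2-1)D(g_1-1)$ is non-zero with probability
$\gg s^{-14}$. When it is, $\Tr(\omega t_2D't_1)\neq0$ with conditional
probability $\gg s^{-2}$. Lemma \ref{lem:konyagin} now gives
\[
\EE\,\|\Tr(u^jt_2D't_1)\|^2\gg s^{-26}.
\]
Finally,
\[
\Tr(u^jt_2D't_1)=\sum_{\alpha,\beta\in\{0,1\}}(-1)^{\alpha+\beta}
\Tr\big((g_1^{\alpha}t_1u^jt_2g_2^{\beta}-1)D\big).
\]
By the triangle and Cauchy--Schwarz inequalities, the last expectation is
at most $16\,\EE\|\Tr((t-1)D)\|^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:corner}}\label{sec:corner}
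We write $\HH$ for Shannon entropy and $\II$ for mutual information. For
probability vectors $P,P'$ we have the standard inequality
\begin{equation}\label{eq:hellinger}
\|\sqrt P-\sqrt{P'}\|_2^2\leq\sum_cP(c)\log\frac{P(c)}{P'(c)}.
\end{equation}
Recall that $\II(y;\sigma)$ is the expectation of the right side when $P$
is the law of $y$ given $\sigma$ and $P'$ is the law of $y$.

In the next proof, conditioning on a random number of observations makes a
further observation nearly independent of a given variable. This device is
known as pinning \cite{Montanari,RT}. We combine it with a choice of group
element for which a conditional entropy is nearly maximal. The result is
an approximate invariance under translations.
\begin{lem}\label{lem:half}
Let $e,f\in R$ be idempotents of rank $O(s^8)$ and $O(k)$ respectively.
Then at least half of the elements of $eRf$ have the form $ehf$ with $h$
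short.
\end{lem}
\begin{proof}
Let $m=\log|eRf|$, which is $O(s^9)$ by \eqref{eq:size}. We may assume
that $m>0$. Take $\theta$ and $\nu$ from Theorem \ref{thm:test}, and put
\[
\eta=\theta/200,\qquad M=\lceil m/\eta\rceil=O(s^{35}).
\]
Let $h$ have the distribution $\mu$ of Lemma \ref{lem:measure} for $W=E$
and $\Lambda=\Lambda_0$, and put $x=hf$. Let $t,t_1,\ldots,t_M$ have
distribution $\nu$, and let $J$ be uniform on $\{0,\ldots,M-1\}$. All
these variables are taken independent. We shall condition on
\[
Z=\big(J,\ t_1,\ldots,t_J,\ (t_1-1)x,\ldots,(t_J-1)x\big).
\]
For every fixed $a\in G$, the chain rule gives
\begin{equation}\label{eq:pin}
\II\big(eax;(t-1)x\mid Z,t\big)
=\frac1M\,\II\big(eax;(t_i,(t_i-1)x)_{i\leq M}\big)\leq\frac mM\leq\eta .
\end{equation}

We first choose $a$. The function $\Phi(a)=\HH(eax\mid Z)$ takes values in
$[0,m]$. Start with $a=1$. As long as some $t'$ with $\nu(t')>0$ satisfies
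$\Phi(at')>\Phi(a)+\eta$, replace $a$ by $at'$. After at most $M$ steps we
reach a short element $a$ such that $\Phi(at')\leq\Phi(a)+\eta$ for all
such $t'$. Fix this $a$, and define random elements of $eRf$ by
\[
y=eax,\qquad\sigma=ea(t-1)x .
\]
By \eqref{eq:pin} we have $\II(y;\sigma\mid Z,t)\leq\eta$. Since
$y+\sigma=eatx$, and $t$ is independent of $(x,Z)$, we also have
\begin{align*}
\HH(y+\sigma\mid Z,t)&=\EE\,\Phi(at)\leq\Phi(a)+\eta,\\
\HH(y+\sigma\mid Z,t,\sigma)&=\HH(y\mid Z,t,\sigma)\geq\Phi(a)-\eta .
\end{align*}
Thus $\II(y+\sigma;\sigma\mid Z,t)\leq2\eta$.

Let $\phi_Z$ and $\phi_{Z,t,\sigma}$ be the square roots of the laws of
$y$ given $Z$ and given $(Z,t,\sigma)$. Let $\psi_{Z,t}$ be the square
root of the law of $y+\sigma$ given $(Z,t)$. These are unit vectors in
$\ell^2(eRf)$. Write $S_c$ for translation by $c$. By
\eqref{eq:hellinger}, the two bounds on mutual information give
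\[
\EE\|\phi_{Z,t,\sigma}-\phi_Z\|_2^2\leq\eta,\qquad
\EE\|S_\sigma\phi_{Z,t,\sigma}-\psi_{Z,t}\|_2^2\leq2\eta .
\]
Hence $\EE\|S_\sigma\phi_Z-\psi_{Z,t}\|_2^2\leq6\eta$. Let $x'$ have the
same law as $x$ given $Z$, with $x,x',t$ independent given $Z$, and put
$\sigma'=ea(t-1)x'$. The last bound holds for $\sigma'$ too, so
$\EE\|S_{\sigma-\sigma'}\phi_Z-\phi_Z\|_2^2\leq24\eta$. In terms of the
unitary Fourier transform on $eRf$, this reads
\begin{equation}\label{eq:energy}
\EE\sum_{\zeta\in fRe}|\widehat{\phi_Z}(\zeta)|^2\;
\EE\Big[\big|\chi\big(\Tr((t-1)(x-x')\zeta a)\big)-1\big|^2\,\Big|\,Z\Big]
\leq24\eta .
\end{equation}

Call a value of $Z$ \emph{good} if its conditional probability given
$J,t_1,\ldots,t_J$ is at least $2^{3-\Lambda_0}$. By \eqref{eq:size}, once
$t_i$ is fixed, $(t_i-1)x$ has $2^{O(s^2)}$ possible values. Therefore $Z$
fails to be good with probability at most
$2^{O(s^{37})}2^{3-\Lambda_0}\leq1/2$.

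Let $Z$ be good and $0\neq\zeta\in fRe$. Apply \eqref{eq:spread} to a
non-zero vector of $\zeta E$. It shows that, given $Z$, the element
$x\zeta=h\zeta$ takes each value with probability at most $1/2$. So
$(x-x')\zeta a\neq0$ with conditional probability at least $1/2$. By
Theorem \ref{thm:test}, the inner expectation in \eqref{eq:energy} is then
at least $\theta/2$.

It follows that some good value of $Z$ satisfies
\[
\sum_{\zeta\neq0}|\widehat{\phi_Z}(\zeta)|^2\leq96\eta/\theta<\tfrac12 .
\]
Then $|\widehat{\phi_Z}(0)|^2>1/2$. By the Cauchy--Schwarz inequality,
$\phi_Z$ is non-zero on more than half of $eRf$. Every point at which it
is non-zero has the form $e(ah)f$ with $ah$ short.
\end{proof}

It remains to pass from half of the values of a large block to all values
of a small one. We do this with the usual estimate for a bilinear
character sum.
\begin{proof}[Proof of Theorem \ref{thm:corner}]
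By \eqref{eq:pairing} we may assume that $e$ and $f$ are idempotents.
Apply Lemma \ref{lem:measure} with
\[
W=e^*E,\qquad\Lambda=2\lceil\log|eRf|\rceil+3=O(s^2),
\]
to obtain $Y$ and $\mu$. The split subspace $W_1=W+\sum_{t\in Y}U_t$ is
invariant under $\langle Y\rangle$ and has dimension
$O(\Lambda k^6)=O(s^8)$. Let $e_1\in R$ be an idempotent with
$e_1^*E=W_1$. For $\gamma\in\langle Y\rangle$ we have
$e_1^*\gamma e^*=\gamma e^*$, and taking adjoints gives
\begin{equation}\label{eq:local}
e\gamma^{-1}e_1=e\gamma^{-1}.
\end{equation}

By Lemma \ref{lem:half}, the set $\mathcal B$ of elements $e_1hf$ with $h$
short contains at least half of $e_1Rf$. Let $b$ be uniform on
$\mathcal B$, and let $\gamma$ be independent of $b$ with distribution
$\mu$. By \eqref{eq:local}, every value of $e\gamma^{-1}b$ has the form
$e(\gamma^{-1}h)f$ with $\gamma^{-1}h$ short. So it is enough to show that
$e\gamma^{-1}b$ takes every value in $eRf$.

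Let $0\neq\zeta\in fRe$. Then $\zeta\gamma^{-1}\in fRe_1$ by
\eqref{eq:local}. Its adjoint is $\gamma\zeta^*$, and
$0\neq\zeta^*E\leq W$. So by \eqref{eq:spread} it takes each value with
probability at most $2^{2-\Lambda}$. The Cauchy--Schwarz inequality and
Parseval's identity yield
\begin{align*}
\big|\EE\,\chi(\Tr(\zeta\gamma^{-1}b))\big|^2
&\leq2^{2-\Lambda}\sum_{\xi\in fRe_1}\big|\EE\,\chi(\Tr(\xi b))\big|^2\\
&=2^{2-\Lambda}\frac{|e_1Rf|}{|\mathcal B|}\leq2^{3-\Lambda}\leq|eRf|^{-2}.
\end{align*}
Thus the expectations of the non-trivial characters of $eRf$ at
$e\gamma^{-1}b$ have moduli summing to less than $1$. By Fourier
inversion, $e\gamma^{-1}b$ takes every value with positive probability.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBS} L. Babai, R. Beals and \'A. Seress, On the diameter of the
symmetric group: polynomial bounds, \emph{Proc. 15th ACM-SIAM Symposium on
Discrete Algorithms} (2004), 1108--1112.
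\bibitem{BS} L. Babai and \'A. Seress, On the diameter of permutation
groups, \emph{European J. Combin.} \textbf{13} (1992), 231--243.
\bibitem{BY} A. Biswas and Y. Yang, A diameter bound for finite simple
groups of large rank, \emph{J. London Math. Soc.} \textbf{95} (2017),
455--474.
\bibitem{BM} P. E. Blanksby and H. L. Montgomery, Algebraic integers near
the unit circle, \emph{Acta Arith.} \textbf{18} (1971), 355--369.
\bibitem{BGT} E. Breuillard, B. Green and T. Tao, Approximate subgroups of
linear groups, \emph{Geom. Funct. Anal.} \textbf{21} (2011), 774--819.
\bibitem{Eberhard} S. Eberhard, Diameter of classical groups generated by
transvections, arXiv:2308.07086.
\bibitem{EJ} S. Eberhard and U. Jezernik, Babai's conjecture for high-rank
classical groups with random generators, \emph{Invent. Math.}
\textbf{227} (2022), 149--210.
\bibitem{EMST} S. Eberhard, E. Maini, L. Sabatini and G. Tracey, Diameter
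bounds for arbitrary finite groups and applications, arXiv:2604.15303.
\bibitem{EMO} A. Eskin, S. Mozes and H. Oh, On uniform exponential growth
for linear groups, \emph{Invent. Math.} \textbf{160} (2005), 1--30.
\bibitem{FW} P. Frankl and R. M. Wilson, Intersection theorems with
geometric consequences, \emph{Combinatorica} \textbf{1} (1981), 357--368.
\bibitem{GHS} M. Garonzi, Z. Halasi and G. Somlai, On the diameter of
Cayley graphs of classical groups with generating sets containing a
transvection, arXiv:2203.03323.
\bibitem{Halasi} Z. Halasi, Diameter of Cayley graphs of $SL(n,p)$ with
generating sets containing a transvection, arXiv:2002.10443.
\bibitem{HMPQ} Z. Halasi, A. Mar\'oti, L. Pyber and Y. Qiao, An improved
diameter bound for finite simple groups of Lie type, \emph{Bull. London
Math. Soc.} \textbf{51} (2019), 645--657.
\bibitem{Helfgott} H. A. Helfgott, Growth and generation in
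$SL_2(\ZZ/p\ZZ)$, \emph{Ann. of Math.} \textbf{167} (2008), 601--623.
\bibitem{HS} H. A. Helfgott and \'A. Seress, On the diameter of
permutation groups, \emph{Ann. of Math.} \textbf{179} (2014), 611--658.
\bibitem{Konyagin} S. V. Konyagin, Estimates for Gaussian sums and
Waring's problem modulo a prime, \emph{Trudy Mat. Inst. Steklov.}
\textbf{198} (1992), 111--124.
\bibitem{LS} M. W. Liebeck and A. Shalev, Diameters of finite simple
groups: sharp bounds and applications, \emph{Ann. of Math.} \textbf{154}
(2001), 383--406.
\bibitem{Montanari} A. Montanari, Estimating random variables from random
sparse observations, \emph{European Trans. Telecommun.} \textbf{19}
(2008), 385--403.
\bibitem{PS} L. Pyber and E. Szab\'o, Growth in finite simple groups of
Lie type, \emph{J. Amer. Math. Soc.} \textbf{29} (2016), 95--146.
\bibitem{RT} P. Raghavendra and N. Tan, Approximating CSPs with global
cardinality constraints using SDP hierarchies, \emph{Proc. 23rd ACM-SIAM
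Symposium on Discrete Algorithms} (2012), 373--387.
\end{thebibliography}

\end{document}
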